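# The computational breakdown point of high-dimensional linear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many high-leverage outliers can a polynomial-time regression estimator tolerate? For Gaussian designs, sparse or dense, we give an explicit threshold in terms of the Christoffel function of the normal law. Below the threshold we give an algorithm. Above it we prove statistical query and low-degree lower bounds. The threshold is a step function of the sample-size exponent. For an arbitrary unknown covariance in dimension $p$, the breakdown point is $0$ below $n=p^2$, is $1/3$ up to $p^4$, is $7/15$ up to $p^6$, and is $1/2$ from then on. The same formula determines the sample exponent of list-decodable regression.

## 1. Introduction

Smucler and Yohai [1] sought a regression estimator that is sparse, efficient on clean data, computable when $p>n$, and resistant to many high-leverage outliers. Their asymptotic theory concerns fixed $p$ and the global minimizer of a non-convex criterion. They also note that their breakdown point $1-1/n$ is arguably vacuous: the penalty alone keeps the estimator bounded.

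We ask instead for which outlier fractions the error can be kept within a constant multiple of the noise level, uniformly in the true coefficients and the dimension. Without computational limits, every fraction below $1/2$ is tolerable once $n\gtrsim s\log p$, where $s$ is the sparsity. We study the question for efficient algorithms.

### 1.1 Model

The clean observations are i.i.d., with
$$y_i^*=\langle\beta_0,x_i^*\rangle+u_i,\qquad x_i^*\sim N(0,\Sigma),\qquad i=1,\dots,n.$$
The vector $\beta_0\in\mathbb R^p$ is $s$-sparse. The noise needs no moments or symmetry, and may depend on $x_i^*$.

The unknown covariance lies in $\mathcal S_\kappa=\{\Sigma:I/\kappa\preceq\Sigma\preceq I\}$. We also allow $\kappa=\infty$, which means that $\Sigma$ is any positive definite matrix and $s=p$. Write $|v|_\Sigma=(v^\top\Sigma v)^{1/2}$ and
$$D=\min(s^2,p).$$

Fix $\varepsilon\in(0,1)$ and put $\alpha=1-\varepsilon$. The observed pairs $(x_i,y_i)$ equal the clean pairs on an unknown set $G$ with $|G|\ge\alpha n$. The other pairs are arbitrary and may depend on the whole clean sample. We treat both standard models:

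- **(H) Gross errors:** $G$ is independent of the clean sample.
- **(R) Replacement:** $G$ may depend on the clean sample.

When $\varepsilon\ge1/2$, the estimator may return a short list. This is called list decoding.

### 1.2 Previous results

Least median of squares [2] and MM-estimators [3] have breakdown point $1/2$. However, several classical high-breakdown estimators are NP-hard to compute [4], and the usual resampling algorithms do not inherit their guarantees [5].

For sparse regression, polynomial-time algorithms use $\tilde O(s^2)$ observations when $\varepsilon$ is below a small constant [6–8]. There is evidence that $s^2$ is necessary [8, 9]. For dense regression with arbitrary $\Sigma$, $\tilde O(p^2)$ observations suffice for small $\varepsilon$ [10].

Adil, Błasiok, Chen and Sridharan [11] use $\tilde O(p/\varepsilon^4)$ observations when $\varepsilon\kappa$ is small. When $\varepsilon\kappa$ is large, they prove a low-degree lower bound of $\tilde\Omega(\min\{p\varepsilon^2\kappa^2,\varepsilon^2p^2\})$ and ask whether it can be matched.

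For list decoding with $\Sigma=I$, the known algorithms use $p^{O(1/\alpha^4)}$ observations [12, 13], while the statistical query lower bound is $p^{\Omega(1/\sqrt\alpha)}$ [14]. For arbitrary $\Sigma$, $p^{\mathrm{poly}(1/\alpha)}$ observations suffice [15].

### 1.3 Results

Let $Z\sim N(0,1)$, and let $h_j=\mathrm{He}_j/\sqrt{j!}$ be the orthonormal Hermite polynomials. Put
$$K_t(a,b)=\sum_{j=0}^t h_j(a)h_j(b),\qquad K_t(a)=K_t(a,a).$$
In model (H), let $m(z)=\alpha$. In model (R), let $m(z)=\mathbf 1\{|z|\le z_\varepsilon\}$, where $\mathbb P(|Z|>z_\varepsilon)=\varepsilon$. Define
$$\boxed{\ \Gamma_t(\varepsilon,\kappa)=\mathbb E\big[m(Z)\,K_t(Z/\sqrt\kappa)\big].\ }$$

**Theorem 1 (algorithm).** Fix a model and $\varepsilon,\kappa,t$ with $\Gamma_t(\varepsilon,\kappa)>1$. There are constants $\delta_0,C>0$, and for each $\gamma>0$ a constant $C_\gamma$, such that the following holds. Suppose that $\mathbb P(|u_1|>\sigma)\le\delta_0$ and
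$$n\ge C_\gamma\min\{s(s+\log(ep)),\,p\}^t\,\log(ep).\tag{1}$$
Given $\xi>0$, a deterministic algorithm returns at most $2/\alpha$ vectors, each $s$-sparse. With probability at least $1-\gamma$, one of them satisfies
$$|\hat\beta-\beta_0|_\Sigma\le C\sigma+\xi .$$
If $\varepsilon<1/2$, it returns a single vector. It does not need to know $\sigma$. Its running time is polynomial in $n$, $p^t$ and $\log(2+\max_i|y_i|/\xi)$.

We use real arithmetic and count eigendecompositions and semidefinite programs as polynomial-time operations. The degree of the polynomial is absolute for finite $\kappa$, and is $O(1/\alpha)$ for $\kappa=\infty$.

A statistical query (SQ) algorithm submits functions $\psi$ of one observation with values in $[0,1]$. The oracle $\mathrm{VSTAT}(n)$, which models $n$ observations, returns the mean $\bar\psi$ up to error $\max\{1/n,\sqrt{\bar\psi(1-\bar\psi)/n}\}$ [16].

**Theorem 2 (lower bound).** Fix a model and $\varepsilon,\kappa,t\ge0$ with $\Gamma_t(\varepsilon,\kappa)<1$. Fix $\Lambda\ge1$ and $\gamma\in(0,1)$, and put $c=\gamma/(8t+8)$. There is a family of laws $P_v$, with a prior on $v$, whose i.i.d. samples are instances of the model with probability $1-e^{-\Omega(n)}$. The noise is independent $N(0,\sigma^2)$, with $\sigma>0$ fixed. If $n\le D^{t+1-\gamma}$ and $D\to\infty$, then:

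**(a)** An algorithm making at most $\exp(D^c)$ queries to an adversarial $\mathrm{VSTAT}(n)$ oracle, and returning at most $\exp(D^c)$ vectors, achieves $|\hat\beta-\beta_0|_\Sigma\le\Lambda\sigma$ with probability $o(1)$.

**(b)** There is a law $P_0$, under which $x$ and $y$ are independent, such that
$$\big|\mathbb E_v\mathbb E_{P_v^n}f-\mathbb E_{P_0^n}f\big|\le o(1)\,(\operatorname{Var}_{P_0^n}f)^{1/2}$$
whenever $f$ is a sum of square-integrable functions of at most $D^c$ observations each. This includes all polynomials of degree at most $D^c$.

Thus, for sample sizes between $D^t$ and $D^{t+1}$, the threshold is $\varepsilon_t=\sup\{\varepsilon:\Gamma_t>1\}$, with $\sup\emptyset=0$. The *computational breakdown point* is $\min(1/2,\varepsilon_t)$. To my knowledge, each of the following sharp statements is new.

1. **Sparse regression.** Since $K_1(a)=1+a^2$ and $K_2(a)=(3+a^4)/2$, model (H) has
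$$\varepsilon_1=\frac1{1+\kappa},\qquad \varepsilon_2=\frac{\kappa^2+3}{3\kappa^2+3}.$$
For $\Sigma=I$, breakdown point $1/2$ is therefore attained with $\tilde O(s^2)$ observations. In model (R) with $\Sigma=I$, $\varepsilon_1\approx0.26$.

2. **Conditioning.** For fixed $\kappa$ and fixed $\varepsilon>1/(1+\kappa)$, dense regression requires $p^{2-o(1)}$ observations. For such parameters, SQ algorithms cannot match the bound of [11].

3. **Arbitrary covariance.** In both models, $\varepsilon_t=1-1/K_t(0)$. Here $K_t(0)=(2l+1)\binom{2l}{l}4^{-l}$ with $l=\lfloor t/2\rfloor$, which gives:

| $n=p^a$ | $a<2$ | $2<a<4$ | $4<a<6$ | $a>6$ |
|---|---|---|---|---|
| computational breakdown point | $0$ | $1/3$ | $7/15$ | $1/2$ |

4. **List decoding.** In model (H) with $\Sigma=I$, we have $\Gamma_t=\alpha(t+1)$. For non-integer $1/\alpha$, the sample complexity is therefore $D^{\lfloor1/\alpha\rfloor}$, up to logarithms in the upper bound and $D^{o(1)}$ in the lower bound. For arbitrary $\Sigma$, the exponent is asymptotic to $\pi/(2\alpha^2)$ as $\alpha\to0$.

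This robustness costs no efficiency on clean data. Let $\operatorname{med}(\beta)$ be the $\lceil n/2\rceil$-th smallest absolute residual of $\beta$.

**Corollary 3.** Let $\varepsilon<1/2$ in Theorem 1, and let $\tilde\beta$ be any $s$-sparse estimator. Put $\check\beta=\tilde\beta$ if $\operatorname{med}(\tilde\beta)\le2\operatorname{med}(\hat\beta)$, and $\check\beta=\hat\beta$ otherwise. Then $|\check\beta-\beta_0|_\Sigma=O(\sigma+\xi)$ with probability at least $1-\gamma$.

Suppose also that the data are clean, the noise is independent with a fixed symmetric unimodal density, $s\log(ep)/n\to0$, and $|\tilde\beta-\beta_0|_\Sigma\to0$ in probability. Then $\mathbb P(\check\beta=\tilde\beta)\to1$.

So $\check\beta$ inherits any oracle property of $\tilde\beta$, such as that of the computable estimators in [17].

**Scope.** Theorem 2 concerns SQ and low-degree methods. It is the standard evidence for hardness, but it does not cover all polynomial-time algorithms, and such predictions can fail [18]. The boundary cases $\Gamma_t=1$ are not decided. The constants in Theorem 1 are very large, and I do not claim that the algorithm is practical.

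### 1.4 The idea, and credit

Classically, $1/K_t(b)$ is the supremum of the mass at $b$ among laws with Gaussian moments through order $2t$. Among observations with a common residual, the clean ones have nearly a common projection $b$ on the direction of the estimation error. Hiding them from $2t$ moments takes $K_t(b)$ observations per clean observation. The total needed is $\Gamma_tn$, and only $n$ are available. Both theorems come from this count.

Filtering and multi-filtering are standard [19], and Lemma 6 is a variant of the covariance result of [20]. Chen, Compton, Kane and Li [21] use nearly lossless filtering of Hermite tensors, followed by flattening, for list-decodable mean estimation. Our minimum-norm version is what gives the optimal sample exponent. X. Li [22] uses the Christoffel function to prove barriers for moment certificates in halfspace learning. The lower bound uses the hidden-direction framework of [23], conditioned on the response and smoothed as in [10, 14].

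## 2. Preliminaries

Write $K=K_t$. The identities $h_j'=\sqrt j\,h_{j-1}$ and $ah_j=\sqrt{j+1}\,h_{j+1}+\sqrt j\,h_{j-1}$ give
$$K'(a)=2a\big(h_{t-1}(a)^2+h_{t-3}(a)^2+\cdots\big).$$
Hence $K$ is even and nondecreasing in $|a|$, and $\Gamma_t$ is nonincreasing in $\kappa$. Since $\Gamma_0=\alpha$, Theorem 1 concerns only $t\ge1$.

**Filtering.** Let $w\in[0,1]^n$ be weights and $q_i\ge0$ scores, with $\sum w_iq_i>0$. A *filter step* multiplies $w_i$ by $1-q_i/\max\{q_l:w_l>0\}$. It sets at least one positive weight to zero. If
$$\sum_{i\in G}q_i\le\ell\sum_iw_iq_i,\tag{2}$$
then at most an $\ell$ fraction of the removed weight comes from $G$. So any sequence of steps satisfying (2) removes weight at most $\ell n$ from $G$.

**Hermite tensors.** For a symmetric matrix $S$, define symmetric tensors $H_j^S(x)$ by
$$\exp\big(\langle v,x\rangle-v^\top Sv/2\big)=\sum_{j\ge0}\langle H_j^S(x),v^{\otimes j}\rangle/j!.$$
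For $S\succ0$, we have $\langle H_j^S(x),v^{\otimes j}\rangle=|v|_S^j\,\mathrm{He}_j(\langle v,x\rangle/|v|_S)$. If $x\sim N(0,\Sigma)$ and $\Sigma\preceq I$, then $\mathbb E\langle Q,H_j^\Sigma(x)\rangle^2\le j!\|Q\|_F^2$.

**Two modes.** We use the *sparse mode* if the first term attains the minimum in (1), and the *dense mode* otherwise. We will choose a large constant multiple $k$ of $s$, and then a small constant $\omega\in(0,1)$.

In the dense mode, every vector counts as sparse and truncations are omitted. If $s<p$, we truncate the final output to its $s$ largest entries. This multiplies the error by at most $2\sqrt\kappa$.

For a symmetric tensor $Q$ of order $j$, define a norm $N(Q)$ as follows.

- Sparse mode: $N(Q)=\max_{0\le l\le j}k^{-l/2}\sum_{a\in[p]^l}\|Q_a\|_F$, where $Q_a$ is obtained by fixing the first $l$ indices.
- Dense mode: $N(Q)$ is the nuclear norm of $Q$ viewed as a $p^{\lfloor j/2\rfloor}\times p^{\lceil j/2\rceil}$ matrix.

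In both modes, $N(v^{\otimes j})\le1$ for every $k$-sparse unit vector $v$. Let $\mathcal Q_j$ be the set of symmetric $Q$ of order $j$ with $N(Q)\le1$. When $t=1$, we also require $Q\succeq0$ in $\mathcal Q_2$.

Let $\mathcal M$ be the set of positive semidefinite $p^2\times p^2$ matrices with trace at most $1$. In the sparse mode, also require $\|M\|_1\le(k/\omega)^2$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are entrywise. For a $p\times p$ matrix $z$, regarded as a vector, put $|z|_M^2=z^\top Mz$.

**Lemma 4.** Fix $k/s$, $\omega$ and $\delta_0$, and let $\Sigma\preceq I$. Under (1), the following hold with probability at least $1-\gamma$.

**(C1)** For every $k$-sparse $v\ne0$ and $\theta\ge0$, the numbers $z_i=\langle v,x_i^*\rangle/|v|_\Sigma$ satisfy
$$\Big|\tfrac1n\#\{i:|z_i|>\theta\}-\mathbb P(|Z|>\theta)\Big|\le\omega,\qquad \tfrac1n\#\{i\in G:|z_i|>\theta\}\ge\mathbb E[m(Z);|Z|>\theta]-\omega .$$

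**(C2)** For $j\le2t$ and every symmetric $Q$,
$$\tfrac1n\sum_i|\langle Q,H_j^\Sigma(x_i^*)\rangle|\le\sqrt{j!}\,\|Q\|_F+\omega N(Q).$$

**(C3)** If $t\ge2$, then $\sum_i|x_i^*x_i^{*\top}-\Sigma|_M^2\le3n$ for every $M\in\mathcal M$.

**(C4)** At most $2\delta_0n$ indices have $|u_i|>\sigma$.

In the dense mode, these hold simultaneously for all invertible linear images of the design whose covariance is at most $I$.

*Proof.* Condition (C4) follows from Hoeffding's inequality. The sets in (C1) have VC dimension $O(k\log(ep))$ in the sparse mode and $O(p)$ in the dense mode. The VC inequality gives the first bound. In model (H), apply it also on $G$ to get the second. In model (R), the second follows from the first, since $\mathbb E[m(Z);|Z|>\theta]=(\mathbb P(|Z|>\theta)-\varepsilon)_+$.

We use the following inequality [24]. For independent centered $d_1\times d_2$ random matrices $X_i$, with $d=d_1+d_2$,
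$$\mathbb E\Big\|\sum X_i\Big\|\le C\big(\sqrt{V\log d}+L_*\log d\big).\tag{3}$$
Here $V=\max\{\|\sum\mathbb EX_iX_i^\top\|,\|\sum\mathbb EX_i^\top X_i\|\}$ and $L_*^2=\mathbb E\max_i\|X_i\|^2$.

For (C2), let $T=n^{-1}\sum_i\varsigma_iH_j^\Sigma(x_i^*)$, with independent random signs $\varsigma_i$. By symmetrization, contraction and Markov's inequality, it suffices to make $\mathbb E\sup_{N(Q)\le1}\langle Q,T\rangle$ small.

In the sparse mode, the supremum is at most $k^{j/2}\|T\|_\infty$. Each entry of $H_j^\Sigma$ is a Gaussian polynomial of degree $j$ with second moment at most $j!$. Apply (3) to the diagonal matrix of these entries, and bound $L_*$ by Gaussian hypercontractivity. This gives
$$\mathbb E\|T\|_\infty\le C\Big(\sqrt{\log(ep)/n}+\log(ep)\log^{j/2}(enp)/n\Big).\tag{4}$$
Under (1), $k^{j/2}$ times this bound is arbitrarily small when $C_\gamma$ is large.

In the dense mode, first let $\Sigma=I$. The supremum is at most the operator norm of the flattened $T$. For a unit tensor $U$ on either side of the flattening,
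$$\sum_a\mathbb E\langle H_j^I,U\otimes e_a\rangle^2\le j!\,p^t,$$
so $V\le j!p^t/n$. The formula $H_j^I(x)=\mathbb E_g(x+\mathrm ig)^{\otimes j}$, with $g\sim N(0,I)$, gives $\|H_j^I(x)\|_F\le C(|x|^2+p)^{j/2}$. Hence $L_*\le C(p+\log n)^t/n$, and (3) suffices.

For (C3), put $z=xx^\top-\Sigma$. Then $\mathbb E|z|_M^2\le2$, so it remains to control the empirical deviation of $zz^\top$. In the sparse mode, its entries are polynomials of degree four with bounded variance. They obey (4) with $j=4$, which suffices because $\|M\|_1\le(k/\omega)^2$ and $t\ge2$. In the dense mode, apply (3). Cauchy–Schwarz and hypercontractivity give $V\le Cp^2/n$, and $L_*\le C(p+\log n)^2/n$.

Finally, a linear image with covariance at most $I$ has the form $Bg$, where $g$ is the whitened design and $\|B\|\le1$. Pulling $Q$ and $M$ back by $B$ does not increase Frobenius norms, nuclear norms or traces. ∎

From now on we work on this event. Condition (C1) implies, for $k$-sparse $v\neq0$,
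$$\#\{i\in G:|\langle v,x_i\rangle|\le\theta|v|_\Sigma\}\le(\theta+\omega)n,\qquad \#\{i\in G:|\langle v,x_i\rangle|>\theta|v|_\Sigma\}\le(\theta^{-2}+\omega)n.\tag{5}$$

## 3. A reference covariance

Call $S$ a *$(\kappa,\lambda,A)$-reference* if $\lambda I\preceq S\preceq I$, $S/\kappa\preceq\Sigma\preceq I$, and
$$\frac1n\sum_{i\in G}\langle Q,H_j^S(x_i)\rangle_+\le A(\|Q\|_F+\omega)\qquad(1\le j\le2t,\ Q\in\mathcal Q_j).\tag{6}$$

If $t=1$ and $\Sigma\in\mathcal S_\kappa$ with $\kappa<\infty$, then $I$ is a $(\kappa,1,2)$-reference. This follows from (C2), because $\langle Q,xx^\top-I\rangle\le\langle Q,xx^\top-\Sigma\rangle$ for $Q\succeq0$.

For the rest of this section, let $t\ge2$. In the dense mode put $\|E\|_\diamond=\|E\|_F$. In the sparse mode put
$$\|E\|_\diamond=\min_{E=E_1+E_2}\Big(\|E_1\|_F+\frac k\omega\|E_2\|_\infty\Big)=\max\Big\{\langle Q,E\rangle:\|Q\|_F\le1,\ \|Q\|_1\le\frac k\omega\Big\}.$$
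The equality is norm duality. Taking $M=Q\otimes Q$ shows that $\|E\|_\diamond\le\sup_{M\in\mathcal M}|E|_M$ in both modes.

**Lemma 5.** If $\|\Sigma-S\|_\diamond\le C'$, then (6) holds with $A$ depending only on $C'$ and $t$.

*Proof.* Put $E=\Sigma-S$, and let $\mathcal CQ$ be the contraction of two indices of $Q$ with $E$. Let $\Phi(Q)=\|Q\|_F+\omega N(Q)$. We claim that $\Phi(\mathcal CQ)\le2C'\Phi(Q)$.

In the sparse mode, contraction with $E_1$ multiplies each norm by at most $\|E_1\|_F$. After contraction with $E_2$, both norms are at most $k\|E_2\|_\infty N(Q)$. This proves the claim.

In the dense mode, take a singular value decomposition of the flattened $Q$, and contract one index from each side. The claim follows because $UEV^\top$ has nuclear norm at most $\|U\|_F\|E\|_F\|V\|_F$.

The generating function gives
$$\langle Q,H_j^S(x)\rangle=\sum_{l\le j/2}\frac{j!}{2^l\,l!\,(j-2l)!}\langle\mathcal C^lQ,H_{j-2l}^\Sigma(x)\rangle .$$
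Apply (C2) to each term. ∎

**Lemma 6.** In polynomial time one can compute at most $2^{2/\alpha}$ symmetric matrices, one of which satisfies $\|\hat\Sigma-\Sigma\|_\diamond\le C_0$. The constant $C_0$ depends only on $\alpha$.

*Proof.* Put $z_i=x_ix_i^\top$, $r^2=48/\alpha^2$ and $C_1=8(6+98r^2)/\alpha$. Start with all weights equal to $1$.

Let $\hat\Sigma$ be the weighted mean of the $z_i$. Maximize $\sum w_i|z_i-\hat\Sigma|_M^2$ over $M\in\mathcal M$. If the maximum is at most $C_1n$, output $\hat\Sigma$.

Otherwise, measure distances using the maximizing $M$. Call $z_i$ *central* if its ball of radius $2r$ has weight at least $\alpha n/2$. Take one of the following actions and repeat.

- If no point is central, or no weight remains, abandon this branch.
- If two central points are more than $6r$ apart, branch in two. Each branch deletes one of their balls.
- Otherwise, choose a central point $z_c$ and filter with scores $|z_i-z_c|_M^2$.

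A path has at most $n$ steps and at most $2/\alpha$ deletions. We show inductively that some path removes weight at most $\alpha n/4$ from $G$.

By (C3), the set $G'=\{i\in G:|z_i-\Sigma|_M\le r\}$ omits at most $\alpha^2n/16$ members of $G$. It therefore has weight at least $\alpha n/2$, and all its points are central.

At a branching, $G'$ misses one of the two balls. Follow the branch that deletes that ball. These deletions remove at most $\alpha n/8$ from $G$ in total.

At a filter step, $|z_c-\Sigma|_M\le7r$. So the scores on $G$ sum to at most $(6+98r^2)n$, while the weighted sum of all scores exceeds $C_1n$. Thus (2) holds with $\ell=\alpha/8$. This completes the induction.

This path is never abandoned. Its output satisfies $(3\alpha/4)|\hat\Sigma-\Sigma|_M^2\le2(C_1+3)$ for every $M\in\mathcal M$. ∎

For finite $\kappa$, replace each output by a nearest point of $\mathcal S_\kappa$ in $\|\cdot\|_\diamond$. This at most doubles the error. By Lemma 5, the list then contains a $(\kappa,1/\kappa,A)$-reference. **The constant $A$ does not depend on $k$ or $\omega$.**

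## 4. Finding a direction

This section contains the sharp step of the algorithm.

**Proposition 7.** Suppose $\Gamma_t(\varepsilon,\kappa)>1$, where $\kappa=\infty$ is allowed. There are constants $c,\delta,L>0$, depending only on the model and $\varepsilon,\kappa,t,\lambda,A$, with the following property.

Given a $(\kappa,\lambda,A)$-reference $S$ and numbers $r_1,\dots,r_n$, one can compute at most $L$ unit vectors in polynomial time. Suppose $\omega\le\delta$. Suppose also that a $k$-sparse unit vector $v$ and a number $\rho>0$ satisfy
$$|r_i-\rho\langle v,x_i\rangle|\le\delta\rho$$
for all but $\delta n$ indices in $G$. Then some output $e$ has $\langle e,v\rangle\ge c$.

*Proof.* Sort the $r_i$ and divide the indices into $J$ consecutive blocks, each of size at most $2n/J$. The constant $J$ is chosen below.

For the analysis, put $a_i=\langle v,x_i\rangle/|v|_S$ and $r_i'=r_i/(\rho|v|_S)$. For $i\in G$, we have $a_i=\tau z_i$, with $z_i$ as in (C1) and $\kappa^{-1/2}\le\tau\le\lambda^{-1/2}$. Define
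$$P_b(a)=K_t(a,b)^2/K(b).$$
Orthonormality and Cauchy–Schwarz give
$$\mathbb EP_b(Z)=1,\qquad 0\le P_b(a)\le K(a),\qquad P_b(b)=K(b).$$

*Step 1: one block has too many clean points.* Write $\Gamma_t=1+4g$. Choose $Y$ so that $F=\min(K,Y)$ satisfies $\mathbb E[m(Z)F(Z/\sqrt\kappa)]\ge1+3g$. Since $F$ is nondecreasing in $|a|$, integrating (C1) over its level sets gives
$$\sum_{i\in G}F(a_i)\ge\sum_{i\in G}F(z_i/\sqrt\kappa)\ge(1+3g-Y\omega)n.$$

Choose $Y'$ with $Y\,\mathbb P(|Z|>\sqrt\lambda\,Y')\le g/4$. By uniform continuity, choose $\zeta\in(0,1)$ such that
$$P_b(a)\ge K(a)-g\qquad\text{whenever }|a|,|b|\le Y',\ |a-b|\le3\zeta .$$
Require $\delta\le\zeta\sqrt\lambda$. Call a block *wide* if its values $r_i'$ span more than $\zeta$.

Discard from $G$, in order:

- the indices with $|r_i'-a_i|>\zeta$, of which there are at most $\delta n$;
- the indices with $|a_i|>Y'$, of which there are at most $(g/(4Y)+\omega)n$;
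- the remaining indices in wide blocks.

The last group has $|r_i'|\le Y'+1$. At most $2(Y'+1)/\zeta+2$ wide blocks meet this range. So for large $J$ and small $\delta$, the set $G^\circ$ that remains satisfies
$$\sum_{i\in G^\circ}K(a_i)\ge(1+2g)n.$$

For each block $B$ meeting $G^\circ$, let $b(B)$ be one of the values $a_i$ with $i\in B\cap G^\circ$. All these values lie within $3\zeta$ of $b(B)$. Hence $\sum_B\sum_{i\in B\cap G^\circ}P_{b(B)}(a_i)\ge(1+g)n$. The block sizes sum to at most $n$. So some block $B$, with $b=b(B)$, satisfies
$$\sum_{i\in B\cap G^\circ}P_b(a_i)-|B|\ge gn/J.\tag{7}$$

*Step 2: the excess survives filtering.* Put $\ell=g/(2JK(Y'))$. Let $w\in[0,1]^B$ satisfy $\sum_{i\in B\cap G}(1-w_i)\le\ell n$. Since $P_b\ge0$, (7) gives
$$\sum_{i\in B}w_i\big(P_b(a_i)-1\big)\ge gn/(2J).$$

Write $P_b-1=\sum_{j=1}^{2t}c_j\mathrm{He}_j$. The polynomial $P_b$ is the square of a polynomial of degree at most $t$ and unit Gaussian norm. Hence $|c_j|\le C_t$ and $c_{2t}\ge0$. Put
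$$T_j(w)=\frac1n\sum_{i\in B}w_iH_j^S(x_i),\qquad c_0=\frac{\lambda^tg}{4tJC_t},\qquad \mathcal F_j(w)=\{Q\in\mathcal Q_j:\langle Q,T_j(w)\rangle\ge c_0\}.$$
It follows that
$$\varsigma v^{\otimes j}\in\mathcal F_j(w)\quad\text{for some }1\le j\le2t\text{ and some sign }\varsigma.\tag{8}$$
The sign is positive when $j=2t$, so the extra constraint for $t=1$ is respected.

*Step 3: the algorithm.* Put $\eta=c_0\ell/(2A)$ and require $\delta\le\eta$. Treat each block separately, starting with weight $1$ on the block and $0$ elsewhere.

For every nonempty $\mathcal F_j(w)$, compute its point $Q_j$ of minimum Frobenius norm. If some $\|Q_j\|_F\le\eta$, filter with scores $\langle Q_j,H_j^S(x_i)\rangle_+$ and repeat.

The weighted scores sum to at least $c_0n$. By (6), the scores on $G$ sum to at most $2A\eta n=\ell c_0n$. So (2) holds, and the loop ends within $n$ steps, having removed at most $\ell n$ from $G$.

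At the end, flatten each $Q_j$ to a $p\times p^{j-1}$ matrix $U_j$. Output its leading $\lceil2/\eta^4\rceil$ left singular vectors (all of them, if there are fewer), with both signs.

*Step 4: correctness.* Consider the final weights on the block in (7), and take $j,\varsigma$ from (8). Then $\eta<\|Q_j\|_F\le1$. Since $Q_j$ is the minimum-norm point of a convex set containing $\varsigma v^{\otimes j}$,
$$\langle Q_j,\varsigma v^{\otimes j}\rangle\ge\|Q_j\|_F^2>\eta^2.$$
Hence $|U_j^\top v|^2>\eta^4$.

The squared singular values of $U_j$ sum to at most $1$. Those not retained are at most $\eta^4/2$, so they contribute at most $\eta^4/2$ to $|U_j^\top v|^2$. Some retained singular vector therefore has $\langle e,v\rangle^2\ge\eta^4/2$. Take $c=\eta^2/2$. ∎

## 5. Proof of Theorem 1 for finite $\kappa$

**Lemma 8 (descent).** Assume $\Gamma_t>1$, and fix $\theta\in(0,1)$ and the parameters of a reference. There are constants $\delta'>0$, $L'$ and $k/s$ with the following property.

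Given a reference, an $s$-sparse $\beta$, a number $\rho>0$ and arbitrary responses $y_i$, one can compute at most $L'$ $s$-sparse vectors in polynomial time. Suppose $\omega\le\delta'$. Let $\beta_*$ be $s$-sparse, with $|\beta_*-\beta|\le\rho$ and $|y_i-\langle\beta_*,x_i\rangle|\le\delta'\rho$ for all but $\delta'n$ indices in $G$. Then some output is within Euclidean distance $\theta\rho$ of $\beta_*$.

*Proof.* Take $c,\delta$ from Proposition 7. They do not depend on $k$, so we may put
$$\nu=\lceil4/c^2\rceil,\quad d=\lceil16/(c\theta)^2\rceil,\quad k_l=2s(\nu+1)^l,\quad k=k_d,\quad\delta'=\delta\theta/2.$$

Build a tree of depth $d$ with root $\beta$. At a node $b$ of depth $l$, apply Proposition 7 to the residuals of $b$. For each output $e$, let $e'$ keep its $\nu k_l$ largest entries, and create the child $b+(c\theta\rho/4)e'$. Output all nodes, each truncated to its $s$ largest entries.

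At depth $l$, the error $\Delta=\beta_*-b$ is $k_l$-sparse. If $|\Delta|\ge\theta\rho/2$, Proposition 7 applies to $v=\Delta/|\Delta|$. For the successful $e$,
$$|\langle e-e',v\rangle|\le\|e-e'\|_\infty\|v\|_1\le\nu^{-1/2}\le c/2.$$
So the squared error of the corresponding child is at most $|\Delta|^2-(c\theta\rho/4)^2$.

Hence some node has error below $\theta\rho/2$. Truncation at most doubles the distance to an $s$-sparse vector. ∎

The next lemma keeps the lists short. It uses the least-quantile criterion of [2].

**Lemma 9 (pruning).** Let $\omega$ and $\delta_0$ be small in terms of $\alpha$. Suppose a list of $s$-sparse vectors contains one with $|\beta-\beta_0|_\Sigma\le e$. Without knowing $e$ or $\sigma$, one can select at most $2/\alpha$ members, one of which has error at most $C_\alpha(\sigma+e)$. If $\alpha>1/2$, one member suffices.

*Proof.* Let $n_0=\lceil\alpha n/2\rceil$. While at least $n_0$ observations remain, select the candidate whose $n_0$-th smallest absolute residual among them is least. Remove those $n_0$ observations. There are at most $2/\alpha$ rounds.

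Put $r=\sigma+4e/\sqrt\alpha$. By (5) and (C4), there is a set $G'\subseteq G$ of size at least $3\alpha n/4$ on which $|u_i|\le\sigma$ and the good candidate has absolute residuals at most $r$. While $n_0$ members of $G'$ remain, every selected threshold is at most $r$.

These rounds remove at least $\alpha n/4$ members of $G'$. So some selected $\beta$ has $|\langle\beta-\beta_0,x_i\rangle|\le r+\sigma$ on at least $\alpha^2n/8$ members of $G$. By (5), $|\beta-\beta_0|_\Sigma\le16(r+\sigma)/\alpha^2$.

Now suppose $d=\alpha-1/2>0$, and take $\omega,2\delta_0\le d/4$. For every $s$-sparse $\beta$,
$$\frac d2|\beta-\beta_0|_\Sigma-\sigma\le\operatorname{med}(\beta)\le\sigma+\frac2{\sqrt d}|\beta-\beta_0|_\Sigma.\tag{9}$$
The upper bound follows from (C4) and the second part of (5). For the lower bound, any half of the data contains at least $3dn/4$ members of $G$ with $|u_i|\le\sigma$; apply the first part of (5). So it suffices to minimize $\operatorname{med}$ over the list. ∎

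This proof uses only (C1) and (C4). Applied to all $s$-sparse vectors, it gives an inefficient estimator for every $\varepsilon<1$ with $n=O(s\log(ep))$. The larger sample sizes in Theorem 2 therefore reflect computational limits only.

**The algorithm.** Put $y_{\max}=\max_i|y_i|$. By (5) and (C4), $|\beta_0|_\Sigma\le2(y_{\max}+\sigma)/\alpha$. Define
$$\rho_l=2^{-l}\cdot4\sqrt\kappa\,y_{\max}/\alpha,\qquad\theta=1/(4\sqrt\kappa\,C_\alpha),\qquad\mathcal L_0=\{0\}.$$
Either $|\beta_0|\le\rho_0$, or the vector $0$ already has error at most $4\sigma/\alpha$.

To form $\mathcal L_{l+1}$, apply Lemma 8 with radius $\rho_l$ to every member of $\mathcal L_l$ and every candidate reference from Section 3. Then prune the outputs by Lemma 9. Stop when $\rho_l\le\xi'$, a small constant multiple of $\xi$. Finally, prune $\bigcup_l\mathcal L_l$.

Take $\omega,2\delta_0\le\delta'$. Suppose $\mathcal L_l$ has a member within Euclidean distance $\rho_l$ of $\beta_0$, and $\sigma\le\min(\delta',\theta)\rho_l$. Then $\mathcal L_{l+1}$ has a member within
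$$\sqrt\kappa\,C_\alpha(\sigma+\theta\rho_l)\le\rho_{l+1}.$$
This continues until $\rho_l=O(\sigma)$ or $\rho_l\le\xi'$. So the union contains a vector with error $O(\sigma+\xi')$, and the final pruning preserves this bound.

There are $O(\log(2+y_{\max}/\xi))$ rounds. Every subroutine terminates in polynomial time on every input, including incorrect references. This proves Theorem 1 for finite $\kappa$. ∎

## 6. Proof of Theorem 1 for arbitrary covariance

Here $\Gamma_t=\alpha K(0)>1$, so $t\ge2$, and we are in the dense mode. We compute polynomially many linear transformations, one of which makes the design well conditioned. Put
$$c_1=\alpha^3/256,\qquad\theta_1=\sqrt{\alpha c_1/12},\qquad\theta_2=\alpha^2\theta_1/32,\qquad\theta=\theta_2\sqrt{\alpha/12}.$$

Condition (C3) in whitened coordinates, followed by Cauchy–Schwarz, gives
$$\sum_{i\in G}\langle v,x_i\rangle^2\le3n|v|_\Sigma^2\qquad\text{for all }v.\tag{10}$$

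Call weights $w$ *good* if $\sum_{i\in G}w_i\ge\alpha n/2$. Let $M_w=n^{-1}\sum w_ix_ix_i^\top$. For good $w$, applying (5) at level $\alpha/8$ gives $M_w\succeq c_1\Sigma$. Hence the transformed design
$$\tilde x_i=\sqrt{c_1}\,M_w^{-1/2}x_i$$
has clean covariance $\tilde\Sigma\preceq I$ and weighted second moment $c_1I$.

**Lemma 10.** There is a constant $\mu>0$ with the following property. In polynomial time one can compute a list of unit vectors which, if $w$ is good and $\lambda_{\min}(\tilde\Sigma)\le\mu$, contains some $v$ with $|v|_{\tilde\Sigma}\le\theta$.

*Proof.* Apply Lemma 6 to the $\tilde x_i$. Project each output in Frobenius norm onto $\{0\preceq S\preceq I\}$. We process all outputs, and analyze one with $\|\hat\Sigma-\tilde\Sigma\|_F\le C_0$.

Put $\lambda=\theta^2/2$, and add an eigenbasis of $\hat\Sigma$ to the list. If at least $(C_0/\lambda)^2$ eigenvalues are below $\lambda$, one of their eigenvectors has $v^\top(\tilde\Sigma-\hat\Sigma)v\le\lambda$. This vector suffices.

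Otherwise, raise those eigenvalues to $\lambda$, obtaining $S$ with $\|S-\tilde\Sigma\|_F\le2C_0$. By Lemma 5, $S$ is an $(\infty,\lambda,A)$-reference. Apply Lemma 8 with all responses zero, $\beta=0$, $\rho=1$ and accuracy $\theta/4$. Add the nonzero outputs, normalized, to the list.

Put $\mu=\min(\theta^2/16,\delta'^3/3)$, and let $\beta_*$ be a unit eigenvector for $\lambda_{\min}(\tilde\Sigma)$. By (10), at most $\delta'n$ members of $G$ have $|\langle\beta_*,\tilde x_i\rangle|>\delta'$. So some output $b$ has $|b-\beta_*|\le\theta/4$. Then $|b|\ge1/2$ and $|b|_{\tilde\Sigma}\le\theta/2$. ∎

Build a tree of weight vectors, starting from $w=(1,\dots,1)$. Discard nodes at which $M_w$ is singular. At each other node, search the list from Lemma 10 for a vector $v$ whose slab
$$\{i:|\langle v,\tilde x_i\rangle|\le\theta_2\}$$
has weight at least $\alpha n/4$. If there is none, the node is a leaf. Otherwise choose one such $v$ and create two children. One filters with scores $\langle v,\tilde x_i\rangle^2$. The other deletes the slab.

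A path has at most $n$ steps and at most $4/\alpha$ deletions. So the tree has at most $(n+1)^{4/\alpha+1}$ nodes.

Follow the filtering child when $|v|_{\tilde\Sigma}\le\theta_1$, and the deleting child otherwise. In the first case, (10) gives (2) with $\ell=\alpha/4$. In the second, (5) shows that the slab contains at most $\alpha^2n/16$ members of $G$. This path removes at most $\alpha n/2$ from $G$, so its leaf is good.

At this leaf, (10) shows that any unit $v$ with $|v|_{\tilde\Sigma}\le\theta$ has slab weight at least $\alpha n/4$. The list therefore contains no such vector. By Lemma 10, $\tilde\Sigma\in\mathcal S_{1/\mu}$.

Since $\Gamma_t(\varepsilon,1/\mu)\ge\Gamma_t(\varepsilon,\infty)>1$, we can run Section 5 at every leaf with $\kappa=1/\mu$. The constant $\mu$ does not depend on $\omega$, so $\omega$ can be chosen small enough for both stages. Transform the outputs back and prune their union. Prediction error is invariant under these changes of coordinates, which completes the proof of Theorem 1. ∎

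*Proof of Corollary 3.* The error bound follows from (9).

On clean data, let $m_0>0$ be the median of $|u|$. Symmetry and unimodality give, for every $a$,
$$\mathbb P(|u-a|\le0.9m_0)\le\mathbb P(|u|\le0.9m_0)<1/2.$$
By the VC inequality, with probability tending to one, every $s$-sparse $\beta$ has $\operatorname{med}(\beta)>0.9m_0$. Consistency of $\tilde\beta$, together with (5) for $\omega\to0$, gives $\operatorname{med}(\tilde\beta)\to m_0$ in probability. So $\tilde\beta$ is accepted with probability tending to one. ∎

## 7. Proof of Theorem 2

By continuity, we may decrease $\varepsilon$ slightly, and replace $\kappa=\infty$ by a large finite value, while keeping $\Gamma_t<1$. We use these modified parameters below.

### 7.1 Matching moments

Let $\mu$ be the measure of mass $\alpha$ defined by $\int f\,d\mu=\mathbb E[m(Z)f(Z/\sqrt\kappa)]$. Since $\int K\,d\mu<1$, there is $\zeta>0$ such that
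$$W(y)=K(y)+\zeta(1+y^2)^{t+1}$$
makes $\pi=W\mu$ a probability measure.

**Lemma 11.** There are measures $\nu_y$, depending measurably on $y$ and supported in one bounded interval, such that
$$B_y=\delta_y/W(y)+\nu_y$$
has the moments of $N(0,1)$ of orders $0,\dots,2t+1$.

*Proof.* For a polynomial $P$ in the variable $a$, put $L_y(P)=\mathbb EP(Z)-P(y)/W(y)$. If $\deg P\le t$, then $P(y)^2\le K(y)\mathbb EP(Z)^2$. Also $\sup K/W<1$ and $\sup|y|K/W<\infty$. Hence, uniformly in $y$,
$$L_y(P^2)\ge c'\,\mathbb EP(Z)^2,\qquad|L_y(aP^2)|\le C'\,\mathbb EP(Z)^2.$$

Give the polynomials of degree at most $t$ the inner product $L_y(PQ)$. Define a self-adjoint operator $X$ by $\langle XP,Q\rangle=L_y(aPQ)$. Then $\|X\|\le C'/c'$, and $X^j1=a^j$ for $j\le t$. Consequently
$$\langle X^j1,1\rangle=L_y(a^j)\qquad(0\le j\le2t+1).$$
Let $\nu_y$ be the spectral measure of $X$ at the vector $1$. It depends continuously on $y$. ∎

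### 7.2 The instances

Fix $\rho\in(0,1)$. For a unit vector $v$, define $P_v$ by
$$y\sim\pi,\qquad b\sim B_y,\qquad x\sim N(\rho bv,\ I-\rho^2vv^\top).$$
Let $P_0=N(0,I)\otimes\pi$.

Define the clean law by $y\sim N(0,1/\kappa)$ and $x\mid y\sim N(\rho yv,I-\rho^2vv^\top)$. With $\tau^2=1-\rho^2+\rho^2/\kappa$, this is a Gaussian regression model with
$$\Sigma=I-(1-\tau^2)vv^\top\in\mathcal S_\kappa,\qquad\beta_0=\frac{\rho}{\kappa\tau^2}\,v,\qquad\sigma^2=\frac{1-\rho^2}{\kappa\tau^2}.$$
Choose $\rho$ close enough to $1$ that $\sqrt\kappa\,\Lambda\sigma\le|\beta_0|/4$.

The term $\delta_y/W(y)$ contributes to $P_v$ exactly the clean law multiplied by $m(\sqrt\kappa\,y)$. So we can sample $P_v$ by keeping a clean observation with probability $m(\sqrt\kappa\,y)$, and otherwise drawing from the normalized remainder. In model (H), retention is independent of the observation. Because we decreased $\varepsilon$, the original contamination budget is respected with probability $1-e^{-\Omega(n)}$.

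Let $\ell_v=dP_v/dP_0$. Mehler's formula gives
$$\ell_v(x,y)=\sum_{j\ge0}\rho^jh_j(\langle v,x\rangle)\int h_j\,dB_y,\qquad\sum_{j\ge0}\rho^{2j}h_j(b)^2=\frac{\exp\big(\rho^2b^2/(1+\rho^2)\big)}{\sqrt{1-\rho^4}}.$$
The marginal law of $b$ is $\mu$ plus a compactly supported measure. Since $\mu\le N(0,1/\kappa)$ and $\rho^2/(1+\rho^2)<1/2$, the last expression is integrable. Jensen's inequality shows that $\mathbb E_{P_0}\ell_v^2$ is bounded by a constant $C$.

By Lemma 11, the terms with $1\le j\le2t+1$ vanish. Hermite orthogonality now gives
$$\chi(v,v'):=\mathbb E_{P_0}(\ell_v-1)(\ell_{v'}-1),\qquad|\chi(v,v')|\le C|\langle v,v'\rangle|^{2t+2}.\tag{11}$$

Let $v$ be uniform among vectors with exactly $s$ nonzero entries, each equal to $\pm s^{-1/2}$. Fix such a vector $v'$. The overlap $J$ of their supports is hypergeometric. Its exponential moments are at most those of $\mathrm{Bin}(s,s/p)$ [25]. Since $\sqrt D/s\le1$,
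$$\mathbb E\exp\big(\pm\sqrt D\,\langle v,v'\rangle\big)=\mathbb E\cosh(\sqrt D/s)^J\le\exp(D/p)\le e.\tag{12}$$

### 7.3 Statistical queries

We follow the correlation argument of [16]. Fix a query $\psi$, with means $\bar\psi_v$ and $\bar\psi_0$ under $P_v$ and $P_0$, and variance $V$ under $P_0$. Let $\mathcal E$ be the set of $v$ with $\bar\psi_v-\bar\psi_0>\sqrt{V/(2n)}$, and suppose its prior mass $q$ is positive.

Apply Cauchy–Schwarz to the average of $\ell_v-1$ over $\mathcal E$. Then split according to whether $|\langle v,v'\rangle|\le D^{-1/2+2c}$. By (11) and (12),
$$\frac1{2n}\le\mathbb E[\chi(v,v')\mid v,v'\in\mathcal E]\le CD^{-(t+1)+\gamma/2}+2eCq^{-2}e^{-D^{2c}}.$$
For large $D$, the first term on the right is at most $1/(4n)$. Hence $q\le\exp(-D^{2c}/3)$. The same bound holds for deviations of the opposite sign.

For every other $v$, the deviation $d=|\bar\psi_v-\bar\psi_0|$ satisfies
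$$2nd^2\le V\le\bar\psi_0(1-\bar\psi_0)\le\bar\psi_v(1-\bar\psi_v)+d.$$
So $\bar\psi_0$ is a valid answer of $\mathrm{VSTAT}(n)$ under $P_v$.

Fix the algorithm's randomness and answer each query with its $P_0$-mean. With prior probability $1-o(1)$, all of these at most $\exp(D^c)$ answers are valid. The resulting list does not depend on $v$.

If one vector has error at most $\Lambda\sigma$ for both $v$ and $v'$, then $|v-v'|\le1/2$, so $\langle v,v'\rangle\ge1/2$. By (12), each output succeeds on prior mass at most $e^{1-\sqrt D/2}$. A union bound proves (a).

### 7.4 Low degree

Expand the likelihood ratio of the sample as
$$\prod_{i=1}^n\ell_v(x_i,y_i)=\sum_{I\subseteq[n]}\prod_{i\in I}\big(\ell_v(x_i,y_i)-1\big).$$
Under $P_0^n$, terms with different $I$ are orthogonal, and terms with $|I|>D^c$ are orthogonal to $f$. Cauchy–Schwarz gives
$$\big(\mathbb E_v\mathbb E_{P_v^n}f-\mathbb E_{P_0^n}f\big)^2\le\operatorname{Var}_{P_0^n}(f)\sum_{1\le l\le D^c}\binom nl\,\mathbb E\chi(v,v')^l.$$

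By (12), $\mathbb E|\langle v,v'\rangle|^r\le2e\,r!\,D^{-r/2}$. Together with (11), this bounds the sum by
$$2e\sum_{l\ge1}\left(\frac{Cn\,((2t+2)D^c)^{2t+2}}{D^{t+1}}\right)^l=O(D^{-3\gamma/4}).$$
This proves (b). ∎
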